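\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{nn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{obs}[thm]{Observation}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\numberwithin{equation}{section}

\begin{document}

\title{Property (T) for Automorphism Groups of Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

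\begin{abstract}
We determine when the automorphism group of a free product of large free rank has Kazhdan's property (T). Let $G=A_1*\cdots*A_k*F_n$ be the Grushko decomposition of a finitely generated group, with $n\ge 40000$. Then $\Aut(G)$ has property (T) if and only if $\Out(G)$ does, if and only if every $\Out(A_j)$ does. This follows from a relative statement: for arbitrary finitely generated groups $A_j$, the automorphisms that act on each $A_j$ by a conjugation form a Kazhdan group. The bound on $n$ depends neither on the factors nor on their number. We deduce property (T) for stabilizers of partial bases in free groups and for mapping class groups of many reducible $3$-manifolds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Work of Kaluba, Kielak, Nitsche, Nowak and Ozawa has shown that the automorphism group of the free group $F_n$ has Kazhdan's property (T) for all $n\ge4$ \cite{KNO,KKN,Nit}. The property fails for $n=2$ and $n=3$, see \cite{GLu}. Free groups are the simplest case of a general picture. By the theorems of Grushko and Kurosh, every finitely generated group has a decomposition
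\begin{equation}\label{eq:grushko}
G=A_1*\cdots*A_k*F_n
\end{equation}
in which each $A_j$ is non-trivial, freely indecomposable and not infinite cyclic. The factors $A_j$ are unique up to order and conjugacy, and the integer $n$, the \emph{free rank} of $G$, is unique. Much of the theory of $\Aut(F_n)$ and $\Out(F_n)$ extends to this setting, including presentations \cite{FR,Gil} and outer space \cite{GLe}. Typically one obtains a statement about $\Out(G)$ under hypotheses on the factors and their automorphism groups.

This paper concerns the corresponding question for property (T): for which free products is $\Aut(G)$ or $\Out(G)$ a Kazhdan group? There is one evident obstruction, since a finite index subgroup of $\Out(G)$ surjects onto $\prod_j\Out(A_j)$. When the free rank is small there are others. We show that the evident obstruction is the only one as soon as
\[
n\ge n_0:=40000.
\]
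The argument runs as follows.
\begin{itemize}
\item Our analytic input is the spectral gap for $\SAut(F_n)$ found in \cite{KKN}, which grows linearly in $n$. It implies that vectors attached symmetrically to different basis elements of $F_n$ are almost orthogonal modulo invariant vectors (Lemma~\ref{lem:orth}).
\item Multiplying \emph{two} basis elements by $a\in A_j$ is conjugate, under $\SAut(F_n)$, to multiplying \emph{one} of them by $a$. This forces a correlation of at least $\frac12$ between the associated vectors, and by the previous point most of it must come from invariant vectors. We turn this into a spectral gap.
\item We run this argument with projections onto fixed spaces of whole subgroups, two subgroups at a time. For this reason $n_0$ does not depend on the number of generators of $G$ (Propositions~\ref{prop:trans} and~\ref{prop:conj}).
\item The outcome is a pair of Kazhdan subgroups, one containing the transvections and one containing the partial conjugations by elements of $F_n$. Finally we bound the angle between their fixed spaces (Theorem~\ref{thm:angle}).
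\end{itemize}

\noindent The precise statements are given below.

\subsection{Relative automorphism groups}

Let $A_1,\dots,A_k$ be non-trivial groups, not necessarily freely indecomposable. Put $\cA=(A_1,\dots,A_k)$, $A=A_1*\cdots*A_k$ and $G=A*F_n$. We consider two subgroups of $\Aut(G)$:
\begin{align*}
\Aut(G;\cA)&=\{\phi\mid \text{each restriction $\phi|_{A_j}$ is conjugation by some $g_j\in G$}\},\\
\Aut_A(G)&=\{\phi\mid \phi|_A=\mathrm{id}\}.
\end{align*}

\begin{thm}\label{thm:relative}
If $A_1,\dots,A_k$ are finitely generated and $n\ge n_0$, then $\Aut(G;\cA)$ and $\Aut_A(G)$ have property \textup{(T)}.
\end{thm}

No rigidity is required of the $A_j$. Taking them to be infinite cyclic gives a statement about free groups.

\begin{cor}\label{cor:mccool}
Let $u_1,\dots,u_k$ be part of a basis of $F_N$, with $N-k\ge n_0$. The subgroup of $\Aut(F_N)$ fixing each $u_j$ has property \textup{(T)}. So do the subgroups of $\Aut(F_N)$ and of $\Out(F_N)$ fixing the conjugacy class of each $u_j$.
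\end{cor}

\subsection{The classification in large free rank}

Theorem~\ref{thm:relative}, applied to the decomposition \eqref{eq:grushko}, gives our main result.

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated group with Grushko decomposition \eqref{eq:grushko} and free rank $n\ge n_0$. The following are equivalent:
\begin{enumerate}
\item $\Aut(G)$ has property \textup{(T)};
\item $\Out(G)$ has property \textup{(T)};
\item $\Out(A_j)$ has property \textup{(T)} for every $j$.
\end{enumerate}
\end{thm}

For example, these conditions hold whenever the $A_j$ are finite. They also hold for $\Z^3*\cdots*\Z^3*F_n$, and they fail for $\Z^2*F_n$. Here is a topological consequence.

\begin{cor}\label{cor:3mfd}
Let $P_1,\dots,P_k$ be closed oriented hyperbolic $3$-manifolds.
\begin{enumerate}
\item Let $M$ be the connected sum of $P_1,\dots,P_k$ and $n\ge n_0$ copies of $S^1\times S^2$. Then the mapping class group $\pi_0\Diff^+(M)$ has property \textup{(T)}.
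\item If $k\ge2$, then $P_1\#\cdots\#P_k$ has a finite cover whose mapping class group is infinite and has property \textup{(T)}.
\end{enumerate}
\end{cor}

\begin{rmk}
Some bound on $n$ is needed. For $n=2,3$ the group $\Out(G)$ surjects onto $\Out(F_n)$, so it never has property (T). We have not tried to optimize $n_0$, and we do not settle the range $4\le n<n_0$.
\end{rmk}

\subsection{Uniform Kazhdan constants}

Finite generation enters the proof at a single point. Before that point, all constants are independent of the factors. To state this, let $x_1,\dots,x_n$ be a basis of $F_n$, and let $\Sigma\subseteq\Aut(G)$ consist of
\begin{itemize}
\item the Nielsen transvections $x_i\mapsto x_ix_l^{\pm1}$ and $x_i\mapsto x_l^{\pm1}x_i$, for $i\ne l$;
\item the transvections $x_1\mapsto x_1a$, for $a\in A$;
\item the automorphisms which conjugate some of the factors $A_j$ by $x_1$.
\end{itemize}
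The set $\Sigma$ generates a subgroup $\Gamma$ of index at most two in $\Aut(G;\cA)$, see Proposition~\ref{prop:generation}.

\begin{thm}\label{thm:uniform}
Let $A_1,\dots,A_k$ be arbitrary groups and let $n\ge n_0$. For every unitary representation $V$ of $\Gamma$ and every $v\in V$,
\[
\dist(v,V^\Gamma)\le150\sqrt n\,\sup_{s\in\Sigma}\|sv-v\|.
\]
\end{thm}

The order of growth $\sqrt n$ is optimal (Remark~\ref{rmk:optimal}).

\subsection{Relation to earlier work}

The closest earlier result is the theorem of Kaluba, Kielak and Nowak \cite{KKN}, which is the case $k=0$. We use its quantitative form, Theorem~\ref{thm:KKN} below, as a black box. Its proof is computer assisted; we need no further computation.

For other free products, the previous results known to us are negative or concern weaker properties. Genevois and Varghese \cite{GV} decided when the group of conjugating automorphisms of a graph product has property (T). In particular, $\Aut(G)$ does not have it when $n=0$ and $k\ge2$. Leder \cite{Led} and Andrew \cite{And} gave conditions for $\Aut(G)$ to have Serre's property (FA), which is implied by property (T). For right-angled Artin groups, Sale \cite{Sal} characterized property (T) for the outer automorphism group when the defining graph has no separating intersection of links, and also when every equivalence class of vertices generates an abelian group. Graphs with at least $n_0$ isolated vertices belong to neither class. Theorem~\ref{thm:main} reduces the question for such a graph to its connected components.

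Several of our tools have a history. Deriving property (T) from an inequality $T^2\ge cT$ is the principle behind \cite{Oza} and \cite{KKN}, and averaging over the alternating group is also central to \cite{KKN}. The use of angles between fixed spaces goes back to Dymara and Januszkiewicz \cite{DJ} and to Ershov and Jaikin-Zapirain \cite{EJ}. Lemma~\ref{lem:half} is a non-abelian version of the estimates for almost invariant measures on tori that Burger \cite{Bur}, Shalom \cite{Sha} and Kassabov \cite{Kas} used to prove relative property (T) for $\mathrm{SL}_n(\Z)\ltimes\Z^n$ and related groups.

\section{Automorphisms of free products}\label{sec:aut}

For the rest of the paper, $n\ge n_0$ and $F=F_n$ is free on $x_1,\dots,x_n$. The groups $A_1,\dots,A_k$ are non-trivial and otherwise arbitrary, $A=A_1*\cdots*A_k$, and $G=A*F$. We write $[k]=\{1,\dots,k\}$. Automorphisms are composed as functions.

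\subsection{Elementary automorphisms}

We regard $\Aut(F)$ as a subgroup of $\Aut(G)$ acting trivially on $A$.

\begin{nn}\label{nn:elementary}
\begin{enumerate}
\item Let $S$ be the set of $4n(n-1)$ Nielsen transvections $x_i\mapsto x_ix_l^{\pm1}$ and $x_i\mapsto x_l^{\pm1}x_i$, where $i\neq l$. We call $i$ and $l$ the \emph{indices} of such a transvection. The set $S$ generates the group
\[
H:=\SAut(F)
\]
of automorphisms of $F$ whose action on $\Z^n$ has determinant $1$. This group contains every even permutation $\sigma$, acting by $x_i\mapsto x_{\sigma(i)}$. Let $H_i\subseteq H$ be generated by the elements of $S$ that do not have $i$ as an index.
\item Let $G_i\subseteq G$ be generated by $A$ and the $x_l$ with $l\ne i$. For $w\in G_i$, the \emph{transvection} $r_i(w)$ fixes $G_i$ pointwise and sends $x_i$ to $x_iw$. The map $r_i\colon G_i\to\Aut(G)$ is a homomorphism. We put $M_i=r_i(G_i)$.
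\item Let $J\subseteq[k]$, and let $u$ lie in the subgroup generated by $F$ and the $A_l$ with $l\notin J$. The \emph{partial conjugation} $c_J(u)$ fixes that subgroup pointwise and sends $a$ to $u^{-1}au$ for $a\in A_j$, $j\in J$. The map $c_J$ is a homomorphism. We write $c_j$ for $c_{\{j\}}$.
\end{enumerate}
\end{nn}

\begin{definition}\label{def:groups}
For a subgroup $B\subseteq A$, let $\Lambda(B)=\langle H,r_1(B)\rangle$. We set
\[
\Lambda=\Lambda(A),\qquad K=\langle H,c_1(x_1),\dots,c_k(x_1)\rangle,\qquad \Gamma=\langle\Lambda,K\rangle.
\]
\end{definition}

Thus $\Gamma$ is generated by $\Sigma=S\cup r_1(A)\cup\{c_J(x_1)\mid J\subseteq[k]\}$, as in the introduction. The next observation lists the relations used in our estimates.

\begin{obs}\label{obs:relations}
\begin{enumerate}
\item The group $r_i(A)$ commutes elementwise with $H_i$, and with $r_l(A)$ for $l\ne i$. For an even permutation $\sigma$ and $a\in A$, we have $\sigma r_i(a)\sigma^{-1}=r_{\sigma(i)}(a)$ and $\sigma M_i\sigma^{-1}=M_{\sigma(i)}$.
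\item For $h\in H$ and $u\in F$, we have $hc_J(u)h^{-1}=c_J(h(u))$. The groups $c_1(F),\dots,c_k(F)$ commute with one another, and $c_J(u)=\prod_{j\in J}c_j(u)$.
\item Let $h\in S$ be the transvection $x_2\mapsto x_2x_1^{-1}$, and let $h'=r_1(x_2)\in S$. For all $a\in A$ and $J\subseteq[k]$,
\begin{equation}\label{eq:doubling}
r_1(a)\,r_2(a)=h\,r_1(a)\,h^{-1},\qquad c_J(x_1)\,c_J(x_2)=h'\,c_J(x_1)\,h'^{-1}.
\end{equation}
Indeed, both sides of the first identity send $x_1$ to $x_1a$ and fix $A$ and $x_2x_1^{-1},x_3,\dots,x_n$. The second identity is a case of (2).
\item If $\phi\in\Aut(G)$ fixes $x_i$ and $\phi(G_i)=G_i$, then $\phi r_i(w)\phi^{-1}=r_i(\phi(w))$. Hence $M_i$ is normalized by $H_i$, and by $c_J(x_l)$ for $l\ne i$. Moreover $r_i(A)\subseteq M_i\subseteq\Lambda$.
\end{enumerate}
\end{obs}

\subsection{Generation}

Let $W\subseteq\Aut(G)$ be the group of automorphisms that fix $F$ pointwise and permute the subgroups $A_1,\dots,A_k$. It contains $\prod_j\Aut(A_j)$ with finite index. We recall the classical generating set for $\Aut(G)$.

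\begin{thm}[Fouxe-Rabinovitch \cite{FR}, see also \cite{Gil}]\label{thm:FR}
Suppose that each $A_j$ is freely indecomposable and not infinite cyclic. Then $\Aut(G)$ is generated by $W$ together with
\begin{enumerate}
\item[(i)] the group $\Aut(F)$;
\item[(ii)] the automorphisms $x_i\mapsto x_ia$ and $x_i\mapsto ax_i$, for $a\in A_j$;
\item[(iii)] the partial conjugations $c_j(x_i)$, and $c_j(a)$ for $a\in A_l$ with $l\ne j$.
\end{enumerate}
\end{thm}

Let $\iota\in\Aut(F)$ invert $x_n$ and fix the other basis elements. It normalizes $H$, and commutes with $r_1(A)$ and with each $c_j(x_1)$. Therefore $\Gamma$ has index at most two in $\Gamma^\pm:=\langle\Gamma,\iota\rangle$, and $\Lambda$ has index at most two in $\Lambda^\pm:=\langle\Lambda,\iota\rangle$.

\begin{prop}\label{prop:generation}
\begin{enumerate}
\item We have $\Aut(G;\cA)=\Gamma^\pm$ and $\Aut_A(G)=\Lambda^\pm$.
\item Under the hypothesis of Theorem~\ref{thm:FR}, the subgroup $\Aut(G;\cA)$ is normal in $\Aut(G)$, and the quotient contains $\prod_j\Out(A_j)$ with finite index.
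\end{enumerate}
\end{prop}

\begin{proof}
The inclusions $\Gamma^\pm\subseteq\Aut(G;\cA)$ and $\Lambda^\pm\subseteq\Aut_A(G)$ are clear. For $g\in G$, let $\gamma_g$ be the inner automorphism $z\mapsto g^{-1}zg$.

\medskip

{\bf Step 1. Some elements of $\Gamma^\pm$.}
The group $\Lambda^\pm$ contains the automorphisms (i), and hence also the automorphisms (ii), which are $\Aut(F)$-conjugate to elements of $r_1(A)$. For $a\in A_l$ with $l\ne j$,
\[
r_1(a)\,c_j(x_1)\,r_1(a)^{-1}=c_j(x_1a)=c_j(x_1)\,c_j(a).
\]
So $\Gamma^\pm$ contains the automorphisms (iii).

Next, $\gamma_{x_1}$ is the product of $c_{[k]}(x_1)$ and an element of $H$, so it lies in $\Gamma$. Conjugating by $r_1(a)$ gives $\gamma_{x_1a}\in\Gamma$, and thus $\gamma_a\in\Gamma$ for all $a\in A$. If $a\in A_j$, then $\gamma_a$ is the product of the corresponding element of $\Inn(A_j)\subseteq W$, the $c_l(a)$ with $l\ne j$, and the automorphisms $x_i\mapsto a^{-1}x_ia$. Hence $\Inn(A_j)\subseteq\Gamma^\pm$.

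\medskip

{\bf Step 2. Indecomposable factors.}
Assume the hypothesis of Theorem~\ref{thm:FR}. The group $W$ commutes with $\Aut(F)$, normalizes $r_1(A)$ and permutes the $c_j(x_1)$. So it normalizes $\Gamma^\pm$. By Step~1 and Theorem~\ref{thm:FR}, the subgroup $\Gamma^\pm$ is normal and $\Aut(G)=\Gamma^\pm W$. Distinct factors $A_j$ are not conjugate, and each is its own normalizer in $G$. Therefore
\[
W\cap\Aut(G;\cA)=\prod_j\Inn(A_j)\subseteq\Gamma^\pm.
\]
It follows that $\Aut(G;\cA)=\Gamma^\pm$, and that the quotient of $\Aut(G)$ by this subgroup is $W/\prod_j\Inn(A_j)$. This proves (2).

\medskip

{\bf Step 3. Arbitrary factors.}
Put $\hat A_j=A_j\times\Z^2$ and $\hat G=\hat A_1*\cdots*\hat A_k*F$. These factors have non-trivial center and are not cyclic, so Step~2 applies to $\hat G$. Let $\phi\in\Aut(G;\cA)$ agree with $\gamma_{g_j}$ on $A_j$. Extend it to an endomorphism $\hat\phi$ of $\hat G$ that agrees with $\gamma_{g_j}$ on $\hat A_j$. Extending $\phi^{-1}$ in the same way, using the elements $\phi^{-1}(g_j)^{-1}$, gives an inverse of $\hat\phi$. By Step~2, $\hat\phi$ is a word in the generators of the group $\Gamma^\pm$ of $\hat G$. The retraction $\hat G\to G$ intertwines $\hat\phi$ with $\phi$, and each of these generators with an element of the group $\Gamma^\pm$ of $G$. Hence $\phi\in\Gamma^\pm$.

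\medskip

{\bf Step 4. The pointwise stabilizer.}
The groups $\Aut_A(G)$ and $\Lambda^\pm$ depend only on $A$, and they agree if $A$ is trivial. So we may take $k=1$. Then $c_1(x_1)\in\Inn(G)H$, and Step~3 gives $\Aut(G;\cA)=\Inn(G)\Lambda^\pm$. An element of $\Aut_A(G)$ is therefore a product $\gamma_g\psi$, where $\psi\in\Lambda^\pm$ and $g$ centralizes $A$. Such a $g$ lies in the center of $A$. So $\gamma_g$ is the product of the automorphisms $x_i\mapsto g^{-1}x_ig$, and these lie in $\Lambda^\pm$.
\end{proof}

\section{Fixed vectors and symmetric families}\label{sec:families}

\subsection{Projections}

Let $V$ be a unitary representation of a group containing $H$. In each statement below, it is enough that $V$ be a representation of the groups mentioned there. For a subgroup $L$, let $P_L$ be the orthogonal projection onto the space $V^L$ of $L$-fixed vectors, and let $Q_L=1-P_L$. Thus $\|Q_Lv\|=\dist(v,V^L)$. We abbreviate $P=P_H$.

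\begin{obs}\label{obs:proj}
\begin{enumerate}
\item If $L\subseteq L'$, then $Q_L\le Q_{L'}$.
\item We have $gQ_Lg^{-1}=Q_{gLg^{-1}}$. In particular, if $L'$ normalizes $L$, then $Q_L$ commutes with $L'$ and hence with $Q_{L'}$.
\item We have $\|Q_Lv\|\le\sup_{g\in L}\|gv-v\|$.
\item The projection $P_L$ preserves every closed $L$-invariant subspace. If such a subspace contains no non-zero $L$-fixed vector, then it is orthogonal to $V^L$.
\end{enumerate}
Items (3) and (4) hold because $P_Lv$ lies in the closed convex hull of the orbit $Lv$.
\end{obs}

\begin{lemma}\label{lem:gap}
Let $T$ be a bounded positive operator on a Hilbert space, and let $c>0$. If $\|Ty\|^2\ge c\langle Ty,y\rangle$ for all $y$, then
\[
\langle Ty,y\rangle\ge c\,\dist(y,\ker T)^2\quad\text{for all }y.
\]
\end{lemma}

\begin{proof}
The hypothesis says that $T^2-cT\ge0$. So the spectrum of $T$ is disjoint from $(0,c)$, and the claim follows from the spectral theorem.
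\end{proof}

\subsection{The spectral gap of the free part}

Let $\Delta=\frac12\sum_{s\in S}(1-s)^*(1-s)$ be the Laplacian of $H$. The following is the estimate from which the Kazhdan constants of $\SAut(F_n)$ are derived in \cite{KKN}.

\begin{thm}[Kaluba--Kielak--Nowak {\cite[\S5]{KKN}}]\label{thm:KKN}
Let $n\ge9$ and $\lambda_n=0.138(n-2)/3$. Then $\Delta^2-\lambda_n\Delta$ is a sum of hermitian squares in the real group ring of $\SAut(F_n)$. Consequently, in every unitary representation,
\begin{equation}\label{eq:KKN}
\lambda_n\|Q_Hv\|^2\le\frac12\sum_{s\in S}\|sv-v\|^2.
\end{equation}
\end{thm}

Since $n\ge40000$, we have
\begin{equation}\label{eq:numerics}
\frac{32}{\lambda_n}\le0.018,\qquad \frac{2n(n-1)}{\lambda_n}\le49n.
\end{equation}
In particular,
\begin{equation}\label{eq:Hkazhdan}
\|Q_Hv\|\le7\sqrt n\,\max_{s\in S}\|sv-v\|.
\end{equation}

\begin{rmk}
The numerical value of $\lambda_n$ affects only our explicit constants. For the existence of some absolute $n_0$ in Theorems~\ref{thm:relative} and~\ref{thm:main}, it is enough that \eqref{eq:KKN} holds with $\lambda_n\to\infty$.
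\end{rmk}

\subsection{Symmetric families}

\begin{definition}\label{def:family}
A tuple $(v_1,\dots,v_n)$ of vectors in $V$ is a \emph{symmetric family} if each $v_i$ is fixed by $H_i$, and $\sigma v_i=v_{\sigma(i)}$ for every even permutation $\sigma$. Its \emph{mean} is $\bar v=\frac1n\sum_iv_i$.
\end{definition}

Even permutations lie in $H$. So in a symmetric family, neither $\|v_i\|$ nor $Pv_i$ depends on $i$, and $P\bar v=Pv_1$.

\begin{ex}\label{ex:families}
Let $y\in V^H$. By Observations~\ref{obs:relations} and~\ref{obs:proj}(2), each of the following defines a symmetric family:
\begin{enumerate}
\item $v_i=y-s_iy$ or $v_i=y-s_i^{-1}y$, where $s_i=r_i(a)$ for a fixed $a\in A$, or $s_i=c_J(x_i)$ for a fixed $J$;
\item $v_i=Q_{r_i(B)}\,y$, for a fixed subgroup $B\subseteq A$;
\item $v_i=Q_{M_i}\,y$.
\end{enumerate}
\end{ex}

\begin{lemma}\label{lem:orth}
Let $(v_i)$ and $(w_i)$ be symmetric families, and put $\eta=\frac1{48}$. Then
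\begin{enumerate}
\item $\|\bar v-Pv_1\|^2\le0.018\,\|v_1\|^2$;
\item $|\langle Pv_1,Pw_1\rangle-\langle v_1,w_2\rangle|\le\eta\,\|v_1\|\,\|w_1\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An element $s\in S$ fixes $v_i$ unless $i$ is one of its two indices. Thus $\|s\bar v-\bar v\|\le4\|v_1\|/n$. By \eqref{eq:KKN},
\[
\lambda_n\|Q_H\bar v\|^2\le\frac12\cdot4n(n-1)\cdot\frac{16\|v_1\|^2}{n^2}\le32\|v_1\|^2.
\]
Since $Q_H\bar v=\bar v-Pv_1$, the claim follows from \eqref{eq:numerics}.

(2) The alternating group is $2$-transitive. So $\langle v_i,w_l\rangle$ equals $\langle v_1,w_2\rangle$ when $i\ne l$, and equals $\langle v_1,w_1\rangle$ when $i=l$. Computing $\langle\bar v,\bar w\rangle$ in two ways gives
\[
\langle Pv_1,Pw_1\rangle+\langle Q_H\bar v,Q_H\bar w\rangle
=\langle v_1,w_2\rangle+\frac1n\big(\langle v_1,w_1\rangle-\langle v_1,w_2\rangle\big).
\]
Now use (1), the Cauchy--Schwarz inequality, and $0.018+2/n\le\eta$.
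\end{proof}

\section{Transvections and partial conjugations}\label{sec:pieces}

In this section we estimate the distance from a vector $y\in V^H$ to each of the spaces $V^\Lambda$ and $V^K$. Both are subspaces of $V^H$.

\subsection{Adjoining one automorphism}

\begin{prop}\label{prop:one}
Let $s_i=r_i(a)$ for some $a\in A$, or let $s_i=c_J(x_i)$ for some $J\subseteq[k]$. Put $L=\langle H,s_1\rangle$. Then
\[
\|Q_Ly\|\le\|s_1y-y\|\quad\text{for all }y\in V^H.
\]
\end{prop}

\begin{proof}
Define a positive operator $T$ on $V^H$ by
\[
Ty=\tfrac14P(1-s_1)^*(1-s_1)y=\tfrac14P(2-s_1-s_1^{-1})y.
\]
Fix $y\in V^H$ and put $d=\|s_1y-y\|^2$. Then $\langle Ty,y\rangle=d/4$. This shows that $\ker T=V^L$.

Consider the symmetric families $v_i=y-s_i^{-1}y$ and $w_i=y-s_iy$. All of these vectors have squared norm $d$. By \eqref{eq:doubling}, the element $s_1s_2$ is conjugate to $s_1$ by an element of $H$, and that element fixes $y$. Hence
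\[
\|v_1-w_2\|^2=\|s_1s_2y-y\|^2=d.
\]
It follows that $\re\langle v_1,w_2\rangle=d/2$. Using $\|\xi+\zeta\|^2\ge4\re\langle\xi,\zeta\rangle$ and Lemma~\ref{lem:orth}(2), we find
\[
\|Ty\|^2=\tfrac1{16}\|Pv_1+Pw_1\|^2\ge\tfrac14\re\langle Pv_1,Pw_1\rangle
\ge\big(\tfrac12-\eta\big)\frac d4\ge\tfrac14\langle Ty,y\rangle.
\]
This holds for all $y\in V^H$, so Lemma~\ref{lem:gap} gives $d/4\ge\frac14\|Q_Ly\|^2$.
\end{proof}

\subsection{The group of transvections}

Adding up the operators of Proposition~\ref{prop:one} over a generating set of $A$ would produce an error term for each pair of generators. The resulting bound on $n$ would depend on the rank of $A$. We avoid this by working with subgroups.

\begin{lemma}\label{lem:half}
Let $B\subseteq A$ be a subgroup and put $X_i=Q_{r_i(B)}$. Then
\[
\langle X_1y,X_2y\rangle\ge\tfrac12\|X_1y\|^2\quad\text{for all }y\in V^H.
\]
\end{lemma}

\begin{proof}
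By Observations~\ref{obs:relations}(1) and~\ref{obs:proj}(2), the projections $X_1$ and $X_2$ commute with each other, with $r_1(B)$ and with $r_2(B)$. Consider the diagonal subgroup
\[
D=\{r_1(b)\,r_2(b)\mid b\in B\}.
\]
The range of the projection $X_1(1-X_2)$ is $D$-invariant. On it, $r_2(B)$ acts trivially and $r_1(B)$ has no non-zero fixed vector, so $D$ has no non-zero fixed vector. By Observation~\ref{obs:proj}(4), this range is orthogonal to $V^D$. The same holds for $X_2(1-X_1)$. The two ranges are orthogonal to each other, and therefore
\begin{equation}\label{eq:xor}
Q_D\ge X_1(1-X_2)+X_2(1-X_1)=X_1+X_2-2X_1X_2.
\end{equation}
By \eqref{eq:doubling} and Observation~\ref{obs:relations}(1), the groups $D$, $r_1(B)$ and $r_2(B)$ are conjugate under $H$. So $\|Q_Dy\|=\|X_1y\|=\|X_2y\|$. Evaluating \eqref{eq:xor} on $y$ gives
\[
\|X_1y\|^2\ge2\|X_1y\|^2-2\langle X_1y,X_2y\rangle.\qedhere
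\]
\end{proof}

\begin{prop}\label{prop:trans}
Let $B,B'\subseteq A$ be subgroups. For all $y\in V^H$,
\[
\|Q_{\Lambda(\langle B,B'\rangle)}\,y\|^2\le3\big(\|Q_{r_1(B)}\,y\|^2+\|Q_{r_1(B')}\,y\|^2\big).
\]
In particular,
\begin{equation}\label{eq:trans}
\|Q_\Lambda y\|^2\le3\,\|Q_{r_1(A)}\,y\|^2.
\end{equation}
\end{prop}

\begin{proof}
Put $X_i=Q_{r_i(B)}$ and $X'_i=Q_{r_i(B')}$. Define a positive operator $T$ on $V^H$ by $Ty=PX_1y+PX'_1y$. For $y\in V^H$, write $p=\|X_1y\|^2$ and $p'=\|X'_1y\|^2$. Then $\langle Ty,y\rangle=p+p'$, so $\ker T$ is the fixed space of $\Lambda(\langle B,B'\rangle)$.

We apply Lemma~\ref{lem:orth}(2) to the symmetric families $(X_iy)$ and $(X'_iy)$. Together with Lemma~\ref{lem:half}, it gives
\[
\|PX_1y\|^2\ge\big(\tfrac12-\eta\big)p,\qquad\|PX'_1y\|^2\ge\big(\tfrac12-\eta\big)p'.
\]
The groups $r_1(B)$ and $r_2(B')$ commute. So $X_1$ and $X'_2$ are commuting projections, and $\langle X_1y,X'_2y\rangle\ge0$. Hence
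\[
2\re\langle PX_1y,PX'_1y\rangle\ge-2\eta\sqrt{pp'}\ge-\eta(p+p').
\]
Adding the three inequalities, we get
\[
\|Ty\|^2\ge\big(\tfrac12-2\eta\big)(p+p')\ge\tfrac13\langle Ty,y\rangle.
\]
Lemma~\ref{lem:gap} now gives the first claim. For \eqref{eq:trans}, take $B=A$ and $B'$ trivial.
\end{proof}

\begin{cor}\label{cor:fg}
Suppose that $B\subseteq A$ is generated by $a_1,\dots,a_m$, where $m\le2^e$. For all $y\in V^H$,
\[
\|Q_{\Lambda(B)}\,y\|^2\le3^e\sum_{l=1}^m\|r_1(a_l)y-y\|^2.
\]
\end{cor}

\begin{proof}
We use induction on $e$. The case $e=0$ is Proposition~\ref{prop:one}. For $e>0$, split the generators into two sets of size at most $2^{e-1}$, generating subgroups $B'$ and $B''$. Apply Proposition~\ref{prop:trans} to these subgroups. Since $Q_{r_1(B')}\le Q_{\Lambda(B')}$ and $Q_{r_1(B'')}\le Q_{\Lambda(B'')}$, the induction hypothesis gives the claim.
\end{proof}

Note that the constant in Corollary~\ref{cor:fg} grows with $m$, while the condition on $n$ stays the same.

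\subsection{The group of partial conjugations}

\begin{prop}\label{prop:conj}
For all $y\in V^H$,
\[
\|Q_Ky\|^2\le2\max_{J\subseteq[k]}\|c_J(x_1)y-y\|^2.
\]
\end{prop}

\begin{proof}
Write $C_J=c_J(F)$ and $C_j=c_j(F)$, and let $C=C_1\cdots C_k$. We first show that
\begin{equation}\label{eq:randomJ}
Q_C\le2\cdot2^{-k}\sum_{J\subseteq[k]}Q_{C_J}.
\end{equation}
The groups $C_j$ commute with one another. So there is an orthogonal decomposition into $C$-invariant subspaces
\[
V=V^C\oplus V_1\oplus\cdots\oplus V_k,\qquad V_j=P_{C_1}\cdots P_{C_{j-1}}Q_{C_j}V.
\]
All the operators in \eqref{eq:randomJ} preserve this decomposition, and they vanish on $V^C$.

Fix $j$, and a set $J$ with $j\notin J$. The subspace $V_j^{C_J}$ is $C_j$-invariant, and $c_{J\cup\{j\}}(u)$ acts on it as $c_j(u)$ for every $u\in F$. It is thus invariant under $C_{J\cup\{j\}}$, and contains no non-zero vector fixed by that group. By Observation~\ref{obs:proj}(4), it is orthogonal to $V^{C_{J\cup\{j\}}}$. Therefore
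\[
Q_{C_J}+Q_{C_{J\cup\{j\}}}\ge1\quad\text{on }V_j.
\]
Summing over the $2^{k-1}$ sets $J$ that omit $j$ proves \eqref{eq:randomJ} on $V_j$.

Now let $y\in V^H$. The group $H$ normalizes $C$, and $K=CH$. So $P_Cy\in V^K$, and $\|Q_Ky\|\le\|Q_Cy\|$. Also $C_J\subseteq\langle H,c_J(x_1)\rangle$, so Proposition~\ref{prop:one} gives $\|Q_{C_J}y\|\le\|c_J(x_1)y-y\|$. The claim follows by evaluating \eqref{eq:randomJ} on $y$.
\end{proof}

\section{The angle estimate, property (T), and applications}\label{sec:results}

\subsection{The angle estimate: statement}

A group generated by two Kazhdan subgroups need not be a Kazhdan group. To pass from $K$ and $\Lambda$ to $\Gamma$, we need a lower bound on the angle between $V^K$ and $V^\Lambda$.

\begin{thm}\label{thm:angle}
For every unitary representation $V$ of $\Gamma$ and every $y\in V^K$,
\[
\|Q_\Gamma y\|^2\le6\,\|Q_\Lambda y\|^2.
\]
\end{thm}

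We postpone the proof to \S\ref{sec:angle}, and first deduce the results of the introduction.

\begin{cor}\label{cor:combine}
For all $y\in V^H$,
\[
\|Q_\Gamma y\|\le(1+\sqrt6)\,\|Q_Ky\|+\sqrt6\,\|Q_\Lambda y\|.
\]
\end{cor}

\begin{proof}
Put $y'=P_Ky$, so that $\|y-y'\|=\|Q_Ky\|$. Then $\|Q_\Gamma y\|\le\|Q_Ky\|+\|Q_\Gamma y'\|$ and $\|Q_\Lambda y'\|\le\|Q_Ky\|+\|Q_\Lambda y\|$. Apply Theorem~\ref{thm:angle} to $y'$.
\end{proof}

\subsection{Kazhdan constants and property (T)}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $\delta=\sup_{s\in\Sigma}\|sv-v\|$ and $y=Pv$. By \eqref{eq:Hkazhdan}, we have $\|v-y\|\le7\sqrt n\,\delta$. So every element of $\Sigma$ moves $y$ by at most $\delta':=(1+14\sqrt n)\delta$. Proposition~\ref{prop:conj} gives $\|Q_Ky\|\le\sqrt2\,\delta'$. Inequality \eqref{eq:trans} and Observation~\ref{obs:proj}(3) give $\|Q_\Lambda y\|\le\sqrt3\,\delta'$. By Corollary~\ref{cor:combine},
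\[
\|Q_\Gamma y\|\le\big((1+\sqrt6)\sqrt2+\sqrt{18}\big)\delta'\le10\,\delta'.
\]
Hence $\|Q_\Gamma v\|\le(10+147\sqrt n)\delta\le150\sqrt n\,\delta$.
\end{proof}

\begin{rmk}\label{rmk:optimal}
The standard example for $\mathrm{SL}_n(\Z)$, see \cite{Sha,Kas}, shows that the factor $\sqrt n$ is needed. Killing $A$ and abelianizing gives a surjection $\Gamma\to\mathrm{SL}_n(\Z)$. So $\Gamma$ acts on $\ell^2(\Z^n\setminus\{0\})$, with no non-zero fixed vector. The indicator function of the standard basis has norm $\sqrt n$, and each element of $\Sigma$ moves it by at most $\sqrt2$.
\end{rmk}

Below we use the standard permanence properties of property (T) for discrete groups \cite[Chapter~1]{BHV}. It passes to quotients and to extensions, and it holds for a group if and only if it holds for a finite index subgroup.

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
By Proposition~\ref{prop:generation}(1), it is enough to treat $\Gamma$ and $\Lambda$. Let $a_1,\dots,a_m$ generate $A$, and consider the finite set
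\[
\Sigma_0=S\cup\{r_1(a_1),\dots,r_1(a_m)\}\cup\{c_1(x_1),\dots,c_k(x_1)\}.
\]
Let $v$ be a unit vector in a unitary representation of $\Gamma$, and suppose that each element of $\Sigma_0$ moves $v$ by at most $\delta$. As above, $y=Pv$ satisfies $\|v-y\|\le7\sqrt n\,\delta$, and each element of $\Sigma_0$ moves $y$ by at most $\delta'=(1+14\sqrt n)\delta$. Each $c_J(x_1)$ is a product of at most $k$ elements of $\Sigma_0$. So Proposition~\ref{prop:conj} and Corollary~\ref{cor:fg} give
\[
\|Q_Ky\|^2\le2k^2\delta'^2,\qquad\|Q_\Lambda y\|^2\le3^em\,\delta'^2,
\]
where $e$ is chosen with $m\le2^e$. By Corollary~\ref{cor:combine}, we get $\|Q_\Gamma v\|\le R\delta$ for a constant $R$ that depends only on $n$, $k$ and $m$. If $\delta<1/R$, then $P_\Gamma v\ne0$. Thus $\Sigma_0$ is a Kazhdan set for $\Gamma$.

For a representation of $\Lambda$, the same argument uses only \eqref{eq:Hkazhdan} and Corollary~\ref{cor:fg}. It shows that $S\cup\{r_1(a_1),\dots,r_1(a_m)\}$ is a Kazhdan set.
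\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The factors $A_j$ are quotients of $G$, so they are finitely generated. By Theorem~\ref{thm:relative} and Proposition~\ref{prop:generation}(2), $N=\Aut(G;\cA)$ is a normal Kazhdan subgroup of $\Aut(G)$, and $\Aut(G)/N$ has property (T) if and only if (3) holds. This gives (3)$\Rightarrow$(1). Since $N$ contains $\Inn(G)$, there are surjections
\[
\Aut(G)\to\Out(G)\to\Aut(G)/N,
\]
and these give (1)$\Rightarrow$(2)$\Rightarrow$(3).
\end{proof}

\subsection{Partial bases and reducible $3$-manifolds}

\begin{proof}[Proof of Corollary~\ref{cor:mccool}]
Take $A_j=\langle u_j\rangle$ and $n=N-k$. The three groups in the statement are $\Aut_A(F_N)$, $\Aut(F_N;\cA)$, and the image of the latter in $\Out(F_N)$. Apply Theorem~\ref{thm:relative}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3mfd}]
(1) The Grushko factors of $G=\pi_1(M)$ are the groups $A_j=\pi_1(P_j)$. Each $\Out(A_j)$ is finite by Mostow rigidity, so $\Out(G)$ has property (T) by Theorem~\ref{thm:main}. We use two known facts about the homomorphism $\pi_0\Diff^+(M)\to\Out(G)$; see \cite{McC} and \cite[\S2]{HW}, together with \cite{GMT} for the hyperbolic summands. First, its kernel is the finite group generated by twists along embedded spheres. Second, its image contains the classes of the generators (i)--(iii) of Theorem~\ref{thm:FR}. By Proposition~\ref{prop:generation}, the image then has finite index. Hence $\pi_0\Diff^+(M)$ has property (T).

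(2) The groups $A_j$ are infinite and residually finite, so they have finite quotients $E_j$ of order at least $n_0$. Put $E=\prod_jE_j$, and take the cover associated with the surjection $A_1*\cdots*A_k\to E$. It is a connected sum of closed hyperbolic manifolds and copies of $S^1\times S^2$. The number of these copies is the first Betti number of a connected graph with $k|E|$ edges and $|E|+\sum_j|E|/|E_j|$ vertices. As $k\ge2$, this number is
\[
1+|E|\Big(k-1-\sum_j\frac1{|E_j|}\Big)\ge\frac{|E|}2\ge n_0.
\]
So (1) applies. The mapping class group is infinite because its image has finite index in an infinite group.
\end{proof}

\section{Proof of the angle estimate}\label{sec:angle}

The projections $Q_{r_i(A)}$ used in \S\ref{sec:pieces} are poorly adapted to $K$, because partial conjugations do not normalize $r_i(A)$. We replace $r_i(A)$ by the larger group $M_i$, which is normalized by $c_J(x_l)$ for all $l\ne i$. The groups $M_i$ do not commute with one another, so the proof of Lemma~\ref{lem:half} does not apply to them. However, $M_i$ lies between $r_i(A)$ and $\Lambda$, and this is enough to transfer the spectral gap.

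\begin{proof}[Proof of Theorem~\ref{thm:angle}]
Define positive operators $T$ on $V^H$ and $U$ on $V^K$ by
\[
Ty=PQ_{M_1}y,\qquad Uy=P_KQ_{M_1}y.
\]
Since $V^K\subseteq V^H$, we have $Uy=P_KTy$ for $y\in V^K$.

\medskip

{\bf Step 1. A spectral gap for $T$.}
For $y\in V^H$ we have $\langle Ty,y\rangle=\|Q_{M_1}y\|^2$. The inclusions $r_1(A)\subseteq M_1\subseteq\Lambda$ and inequality \eqref{eq:trans} give
\begin{equation}\label{eq:sandwich}
\tfrac13\|Q_\Lambda y\|^2\le\langle Ty,y\rangle\le\|Q_\Lambda y\|^2.
\end{equation}
So $T$ vanishes on $V^\Lambda$. Being self-adjoint, it preserves the orthogonal complement of $V^\Lambda$ in $V^H$, and there $T\ge\frac13$. Consequently
\begin{equation}\label{eq:Tgap}
\|Ty\|^2\ge\tfrac13\langle Ty,y\rangle\quad\text{for all }y\in V^H.
\end{equation}

\medskip

{\bf Step 2. The operator $T$ almost preserves $V^K$.}
Let $y\in V^K$, and consider the symmetric family $v_i=Q_{M_i}y$. Put
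\[
p=\|v_1\|^2=\langle Ty,y\rangle=\langle Uy,y\rangle,\qquad z=Ty=Pv_1.
\]
Let $J\subseteq[k]$ and $c=c_J(x_1)$. This element fixes $y$. By Observation~\ref{obs:relations}(4), it normalizes $M_i$ for every $i\ne1$. So it fixes $v_i$ for every $i\ne1$, and $\|c\bar v-\bar v\|\le2\sqrt p/n$. By Lemma~\ref{lem:orth}(1), we also have $\|z-\bar v\|^2\le0.018\,p$. Therefore
\[
\|cz-z\|^2\le4\Big(\sqrt{0.018}+\frac1n\Big)^2p\le\frac p{12}.
\]
This bound holds for every $J$, and $z\in V^H$. So Proposition~\ref{prop:conj} gives
\begin{equation}\label{eq:leak}
\|Q_Kz\|^2\le\frac p6.
\end{equation}

\medskip

{\bf Step 3. A spectral gap for $U$.}
Combining \eqref{eq:Tgap} and \eqref{eq:leak}, we obtain for all $y\in V^K$
\[
\|Uy\|^2=\|z\|^2-\|Q_Kz\|^2\ge\frac p3-\frac p6=\tfrac16\langle Uy,y\rangle.
\]
The kernel of $U$ is $V^K\cap V^{M_1}$. This equals $V^\Gamma$, because $K$ and $M_1$ generate $\Gamma$. By Lemma~\ref{lem:gap} and the upper bound in \eqref{eq:sandwich},
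\[
\|Q_\Gamma y\|^2\le6\langle Uy,y\rangle=6\langle Ty,y\rangle\le6\,\|Q_\Lambda y\|^2.\qedhere
\]
\end{proof}

\end{document}
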